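\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{enumerate}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Hq}{(\mathrm{H}_q)}
\newcommand{\Pq}{\mathrm{P}_q}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Hypoellipticity of analytic tube complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

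\begin{abstract}
A tube structure is an overdetermined system of complex vector fields invariant under translations, and it defines a differential complex. For real analytic tube structures of arbitrary corank, we give a necessary and sufficient condition for this complex to be hypoelliptic at a point in a given degree. The condition bears on the homology of the sublevel sets of the imaginary parts of the first integrals.

It follows that hypoellipticity at a point is equivalent to its periodic version. We show by a polynomial example that the same statement is false for solvability.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $\varphi$ be a real analytic map from a neighborhood of $0\in\R^n$ to $\R^m$, with $\varphi(0)=0$. The components of $Z=x+i\varphi(t)$ are first integrals of the commuting vector fields
\[
L_j=\frac{\partial}{\partial t_j}-i\sum_{l=1}^m\frac{\partial\varphi_l}{\partial t_j}\frac{\partial}{\partial x_l}\qquad(j=1,\dots,n)
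\]
on $\R^m_x\times\R^n_t$. Such a system is called a tube structure of corank $m$ (see \cite{Tre92}). The operator $\LL u=\sum_j dt_j\wedge L_ju$ makes the forms $u=\sum_Ju_J(x,t)\,dt_J$ into a complex. The Dolbeault complex, the Mizohata complexes and the tangential Cauchy--Riemann complexes of analytic tube manifolds are of this kind.

The complex is \emph{hypoelliptic in degree $q$} at the origin if every germ of $q$-form $u$ with distribution coefficients, such that $\LL u$ is smooth, can be written as
\[
u=\LL v+(\text{a smooth form}).
\]
For $q=0$ this is the hypoellipticity of the system $(L_j)$. For $q>0$ it is local solvability modulo smooth forms.

The problem of characterizing this property goes back to Treves \cite{Tre76}. He considered a version which is global in $x$, and related solvability to the homology of the sublevel sets of the functions $\xi\cdot\varphi$. In degree zero and corank one, Maire \cite{Mai80} proved that hypoellipticity amounts to the absence of a local extremum of $\varphi$, although no subelliptic estimate need hold (\cite{JT06}). He also found a system of corank two which is not hypoelliptic, while no $\xi\cdot\varphi$ has a local extremum. By \cite{BT81,BT82}, that system is analytic hypoelliptic. The version global in $x$ was studied further in \cite{KJC87}, where in particular a necessary and sufficient condition in degree zero is given. For the local problem in higher corank, a sufficient condition in degree zero and an account of the question are in \cite{BR23}. To our knowledge, no characterization covering positive degrees was available for the local problem.

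Here we give one, in every degree and every corank. For $\sigma$ in the unit sphere $S^{m-1}$, set
\[
U_r=[-r,r]^n,\qquad U_r^a=\{t\in U_r\,;\ \sigma\cdot\varphi(t)\le a\}.
\]
We prove in Theorem~\ref{thm:main} that $\LL$ is hypoelliptic in degree $q$ at the origin if and only if the following holds.
\begin{itemize}
\item[$\Hq$] For every small $r>0$ there is $r'\in(0,r)$ with this property: given $M\ge1$, there are $M'\ge M$ and $\delta_0>0$ such that the map
\[
H_q\bigl(U_{r'}^{b+M\delta},U_{r'}^{b-\delta}\bigr)\longrightarrow H_q\bigl(U_r^{b+M'\delta},U_r^{b}\bigr)
\]
is zero for all $\sigma\in S^{m-1}$, $b\in\R$ and $0<\delta\le\delta_0$.
\end{itemize}
Thus a relative cycle in a thin slab has to bound in a slab of proportional thickness. In corank one, this reduces to the vanishing of the reduced homology in degree $q-1$ of the germs of $\{\varphi<0\}$ and $\{\varphi>0\}$. For polynomial $\varphi$ with algebraic coefficients, it can be decided by an algorithm.

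The proof has two parts. For forms periodic in $x$, one is led to de Rham complexes with exponential weights, which we compare with filtered simplicial complexes of bounded size. Subanalytic geometry was used for the exactness of $\LL$ in corank one by Chanillo and Treves \cite{CT97}. The link between exponentially weighted de Rham complexes and the normal form of a filtered complex is the subject of \cite{LNV20}.

The second part is the passage from periodic forms to germs. A cut-off in $x$ creates an error term which is not smooth. We divide it by $H-z$, where $H$ is a first integral, and interpolate in the parameter $z$. This has a small exponential cost, which $\Hq$ is strong enough to absorb. The step is not formal: Theorem~\ref{thm:solv} gives a polynomial tube structure for which the equations $L_ju=f_j$ are solvable for periodic data, but not locally.

The paper has four sections. Section~\ref{se:chains} contains the uniform statements on subanalytic chains that we need. In Section~\ref{se:cochains} we discretize the complex and translate $\Hq$ into estimates. The main theorem is proved in Section~\ref{se:hypo}. Consequences and examples are in Section~\ref{se:ex}.

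\section*{Notations}

We fix $\varphi$, an integer $q$ with $0\le q\le n$, and $r_0>0$ such that $\varphi$ is analytic near $U_{r_0}$. All radii are smaller than $r_0$. We write $\T^m=(\R/2\pi\Z)^m$ and $\Omega_r=\T^m\times(-r,r)^n$.

Chains and homology have complex coefficients. Forms involve only the $dt_j$, and have distribution coefficients unless they are said to be smooth. We write $u\equiv u'$ if $u-u'$ is smooth.

The letters $C$ and $c$ denote positive constants which may change from line to line. They never depend on the direction $\sigma$, on the levels, or on the frequency $\xi$.

\section{Subanalytic chains}\label{se:chains}

We need to fill cycles in the sets $U_r^a$ with bounds independent of $\sigma$ and $a$. This rests on the finiteness properties of subanalytic families, for which we refer to \cite{vdD98,DM96}.

\subsection{Definable families}
We call \emph{definable} the globally subanalytic sets and maps. A set described by a first order formula in definable sets is definable. We use the following facts.

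\begin{enumerate}[(D1)]
\item (Triviality and triangulation.) A definable map is definably trivial over each piece of a finite definable partition of its target, compatibly with finitely many given definable subsets. A compact definable set has a definable triangulation compatible with finitely many given definable subsets. Hence, for a definable family of finite tuples of compact sets, there is a definable family of compatible triangulations with finitely many combinatorial types.
\item (Polynomial bounds.) A definable function on $(0,\varepsilon)$ is bounded by $r^{-p}$ near $r=0$, for some integer $p\geq 1$.
\item (Volume bounds, see \cite{YC04}.) In a definable family of subsets of $U_{r_0}$ of dimension $\le j$, the $j$-dimensional volume is bounded.
\end{enumerate}

\subsection{Bounded chains}
A \emph{simplex} is a definable embedding of a standard simplex into $U_{r_0}$. A \emph{chain} is a finite linear combination of integration currents over simplices. Stokes' formula holds for chains, and they compute the homology of compact definable pairs (\cite{Har75}).

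\begin{definition}
A set of chains is \emph{bounded} if there are a definable family of simplices and a constant $C$ such that each of its elements is a combination of at most $C$ members of the family, with coefficients of modulus $\le C$.
\end{definition}

The boundaries of the elements of a bounded set form a bounded set. By (D3), the mass is bounded on a bounded set.

\begin{lemma}\label{lem:fill}
Let $\gamma$ range over a bounded set of chains, and $(A,B)$ over a definable family of compact pairs in $U_{r_0}$. Whenever $\gamma$ is a relative cycle of $(A,B)$ with zero homology class, one has
\[
\gamma=\partial\beta+\gamma',\qquad\supp\beta\subset A,\quad\supp\gamma'\subset B,
\]
where $\beta$ and $\gamma'$ stay in a bounded set.
\end{lemma}

\begin{proof}
Using (D1), triangulate $U_{r_0}$ compatibly with $A$, $B$ and the simplices of $\gamma$. Then $\gamma$ is simplicial, with bounded coefficients. For each of the finitely many combinatorial types, fix a linear right inverse of $(\beta,\gamma')\mapsto\partial\beta+\gamma'$ on its image.
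\end{proof}

\subsection{Sublevel sets}\label{ss:model}
Fix $r$. Apply (D1) to the map $(\sigma,t)\mapsto(\sigma,\sigma\cdot\varphi(t))$ on $S^{m-1}\times U_r$. For each $\sigma$ we get a finite set of \emph{special values}, of bounded cardinality and containing the extrema of $\sigma\cdot\varphi$, such that $\sigma\cdot\varphi$ is trivial over the complementary intervals.

Let $\Delta$ be a triangulation of $U_r$, as in (D1), compatible with the sets $U_r^a$ for $a$ special. For $a\in\R$, let $\Delta^a$ be the subcomplex $U_r^{a'}$, where $a'$ is the largest special value $\le a$. It is empty if there is no such value. The filtered complexes $\Delta$ have finitely many combinatorial types. By triviality and by the continuity of \v Cech cohomology,
\begin{equation}\label{eq:model}
H_\bullet(\Delta^a)\xrightarrow{\ \sim\ }H_\bullet(U_r^a)\qquad\text{for all }a\in\R.
\end{equation}

For $h>0$, denote by $\Gamma_r$ the complex of those closed cells of the cubical grid with vertices $h\Z^n$ which lie in $U_r$.

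\begin{lemma}\label{lem:pi}
For all $\sigma$ and $h$ there are a chain map $\pi$ from the chains of $\Gamma_r$ to the simplicial chains of $\Delta$, and a linear map $S$ of degree $1$ from the chains of $\Gamma_r$ to chains, such that:
\begin{enumerate}[\rm(i)]
\item $1=\pi+\partial S+S\partial$;
\item if the cell $Q$ lies in $U_r^a$, then $\pi Q$ is supported in $\Delta^a$ and $SQ$ in $U_r^a$;
\item the coefficients of $\pi Q$ are bounded, and $SQ$ stays in a bounded set, independently of $\sigma$, $h$ and $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
We argue by induction on $j=\dim Q$. Let $a$ be the maximum of $\sigma\cdot\varphi$ on $Q$, and $B$ the $j$-skeleton of $\Delta^a$. The chain $Q-S\partial Q$ stays in a bounded set and is supported in $U_r^a$. Its boundary is $\pi\partial Q$. Since $H_j(U_r^a,B)=0$ by \eqref{eq:model}, Lemma~\ref{lem:fill} gives
\[
Q-S\partial Q=\partial SQ+\pi Q
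\]
with $SQ$ supported in $U_r^a$ and $\pi Q$ in $B$, both in a bounded set. The boundary of $\pi Q$ is $\pi\partial Q$, which lies in the $(j-1)$-skeleton. Hence $\pi Q$ has constant multiplicity on each $j$-simplex of $\Delta$, and these multiplicities are bounded.
\end{proof}

\subsection{The slab condition}

\begin{definition}
Let $0<r'<r$, $1\le M\le M'$ and $\delta_0>0$. We say that $\Pq(r',r;M,M',\delta_0)$ holds if the map
\begin{equation}\label{eq:slab}
H_q\bigl(U_{r'}^{b+M\delta},U_{r'}^{b-\delta}\bigr)\longrightarrow H_q\bigl(U_r^{b+M'\delta},U_r^{b}\bigr)
\end{equation}
is zero for all $\sigma\in S^{m-1}$, $b\in\R$ and $0<\delta\le\delta_0$. Condition $\Hq$ reads
\[
\forall r\ \exists r'\ \forall M\ \exists M',\delta_0\colon\quad\Pq(r',r;M,M',\delta_0).
\]
\end{definition}

The property $\Pq$ persists when $r'$, $M$ or $\delta_0$ decreases, and when $r$ or $M'$ increases.

\begin{lemma}\label{lem:powers}\hfill
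\begin{enumerate}[\rm(i)]
\item If $\Hq$ holds, there is an integer $p$ such that, for all small $r$, the property $\Pq(r',r;1,r^{-p},\delta_0)$ holds for some $r'$ and $\delta_0$.
\item If $\Hq$ fails, there are $r$ and an integer $p$ such that, for all large $\nu$, the property $\Pq(1/\nu,r;\nu^p,M',\delta_0)$ fails for all $M'$ and $\delta_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (D1), the vanishing of \eqref{eq:slab} is a definable condition on all the parameters. Hence so is $\Pq$. For (i), apply (D2) to the function of $r$ given by the infimum of the $M'$ that work for $M=1$ and some $r',\delta_0$. For (ii), fix an $r$ for which no $r'$ works, and apply (D2) to the function of $r'$ given by the infimum of the $M$ for which no $M',\delta_0$ work.
\end{proof}

\section{Weighted cochains}\label{se:cochains}

At the frequency $\xi$, the operator $\LL$ becomes the de Rham differential with the weight $e^{-\xi\cdot\varphi}$. We replace forms by cochains on a grid of mesh about $1/|\xi|$, by a smooth variant of Whitney's construction \cite{Whi57}. We then express the slab condition in terms of cochains.

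\subsection{Grids}
For $\xi\in\Z^m$, set $k=2+|\xi|$. From now on $\Gamma_r$ has mesh $h=h_0/k$. The constant $h_0$ is taken small with respect to the finitely many radii that are fixed in each statement. Thus $\Gamma_r$ has $O(k^n)$ cells, and $\xi\cdot\varphi$ has bounded oscillation on sets of diameter $O(h)$.

For a cell $Q$, set $\xi(Q)=\max_Q\xi\cdot\varphi$. Chains and cochains of $\Gamma_r$ carry the dual norms
\[
\|\gamma\|=\sum_Q|\gamma_Q|\,e^{\xi(Q)},\qquad\|w\|=\max_Q|w(Q)|\,e^{-\xi(Q)}.
\]

\begin{lemma}\label{lem:grid}
For the grid of mesh $h$ in $\R^n$, there are linear maps $I$ from forms to cochains, $W$ from cochains to smooth forms, and $K$ of degree $-1$ from forms to forms, such that:
\begin{enumerate}[\rm(i)]
\item $I$ and $W$ commute with $d$, and
\[
IW=1,\qquad\int_QWw=w(Q),\qquad1-WI=dK+Kd;
\]
\item their output near a point depends only on their input within distance $Ch$;
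\item in the variable $t/h$ they are independent of $h$ and commute with integral translations; $I$ is continuous, and $K$ is continuous on each local Sobolev space of integer order.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $h=1$. Let first $n=1$. Choose smooth functions $\theta$ and $\kappa$, supported in $[-\frac34,\frac34]$ and $(-\frac14,\frac14)$ respectively, with $\sum_{j\in\Z}\theta(t-j)=1$ and $\int\kappa=1$. Set $(I\omega)(Q)=\int_Q\kappa*\omega$. On $[j,j+1]$, set
\[
Ww=w(j)\theta(t-j)+w(j+1)\theta(t-j-1),\qquad Ww=w([j,j+1])\,d\theta(t-j-1)
\]
in degree $0$ and $1$, respectively. The first identities follow, since $\theta(t-j)$ is constant within distance $\frac14$ of each integer. As $WI$ fixes the constants, the formula $K(df)=f-WIf$ defines $K$.

For general $n$, let $I$ and $W$ be the tensor products. Denote by $P_j$ and $K_j$ the operators $WI$ and $K$ acting on the $j$-th variable, with the usual sign rule. Then $K=\sum_jP_1\cdots P_{j-1}K_j$ has the required properties.
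\end{proof}

In particular, one has the pointwise bound
\begin{equation}\label{eq:W}
|Ww|\le Ck^n e^{\xi\cdot\varphi}\,\|w\|.
\end{equation}

\subsection{Fourier series}
We write a form on $\Omega_r$ as
\[
u=\sum_{\xi\in\Z^m}e^{i\xi\cdot Z}u_\xi(t),\qquad\text{so that}\qquad(\LL u)_\xi=du_\xi .
\]
A sequence of cochains $w=(w_\xi)$ is \emph{tempered} if $\|w_\xi\|=O(k^N)$ for some $N$, and \emph{rapid} if $\|w_\xi\|=O(k^{-N})$ for all $N$. We set
\[
Iu=(Iu_\xi)_\xi,\qquad Ww=\sum_\xi e^{i\xi\cdot Z}Ww_\xi,\qquad Ku=\sum_\xi e^{i\xi\cdot Z}Ku_\xi.
\]

A \emph{family} is a form depending holomorphically on a parameter $z$ in an open subset of $\C$. It is smooth if it is holomorphic with values in smooth forms. For sequences depending holomorphically on $z$, the above bounds are required to be locally uniform in $z$.

\begin{lemma}\label{lem:fourier}
After an arbitrarily small decrease of the radius, $I$ sends forms to tempered sequences, $W$ sends tempered sequences to forms, and $K$ sends forms to forms. The same holds for smooth forms and rapid sequences, and for families. In particular,
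\begin{equation}\label{eq:homotopy}
\LL u\equiv0\quad\Longrightarrow\quad u\equiv WIu+\LL Ku.
\end{equation}
\end{lemma}

\begin{proof}
The Fourier coefficients of $u$ are $e^{-\xi\cdot\varphi}u_\xi$. They define a distribution if and only if, locally in $t$, they are $O(k^N)$ in $H^{-N}$ for some $N$. They define a smooth form if and only if they are locally $O(k^{-N})$ in $H^N$ for all $N$.

Cutting into $O(k^n)$ pieces of size $h$ and passing to the variable $t/h$ changes these norms at most by powers of $k$. Within distance $Ch$ of a point $t_0$, the functions $e^{\pm\xi\cdot(\varphi-\varphi(t_0))}$ have bounded derivatives in $t/h$. The statement now follows from Lemma~\ref{lem:grid}.
\end{proof}

\subsection{Estimates}

\begin{proposition}\label{pro:est}
Assume $\Pq(r',r;M,M',\delta_0)$, and let $r_1>r$. For $0<D\le\delta_0|\xi|$, every $q$-cochain $w$ on $\Gamma_{r_1}$ can be written on $\Gamma_{r'}$ as $w=dv+\rho$, with
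\[
e^{-D}\|v\|+e^{MD}\|\rho\|\le Ck^n\bigl(\|w\|+e^{M'D}\|dw\|\bigr).
\]
The constant $C$ does not depend on $D$.
\end{proposition}

\begin{proof}
Set $A=k^n(\|w\|+e^{M'D}\|dw\|)$. It is enough to show that
\begin{equation}\label{eq:dual}
|\langle w,\gamma\rangle|\le CA\bigl(e^{D}\|\partial\gamma\|+e^{-MD}\|\gamma\|\bigr)
\end{equation}
for all $q$-chains $\gamma$ of $\Gamma_{r'}$. Indeed, the Hahn--Banach theorem then extends the functional $(\partial\gamma,\gamma)\mapsto\langle w,\gamma\rangle$ to a pair $(v,\rho)$ as required.

Set $\sigma=\xi/|\xi|$, $\delta=D/|\xi|$ and $\omega=Ww$. By \eqref{eq:W}, for chains $\beta$ of the appropriate dimension, staying in a bounded set and supported in $U_r^a$, one has
\begin{equation}\label{eq:int}
\Bigl|\int_\beta\omega\Bigr|\le CAe^{|\xi|a},\qquad\Bigl|\int_\beta d\omega\Bigr|\le CAe^{|\xi|a-M'D}.
\end{equation}
Let $\Delta$, $\pi$ and $S$ be as in \S\ref{ss:model}, for the radius $r'$. Then
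\[
\langle w,\gamma\rangle=\int_\gamma\omega=\int_{\pi\gamma}\omega+\int_{S\gamma}d\omega+\int_{S\partial\gamma}\omega .
\]
Applying \eqref{eq:int} cell by cell, we see that the last two terms satisfy the bound \eqref{eq:dual}.

For the first term, we use the normal form of a filtered complex (\cite{Bar94}). The simplicial chains of $\Delta$ of dimensions $q$ and $q-1$ have bases containing a basis of each step of the filtration, such that $\partial$ sends the elements $e_i$ of the first basis to zero or to pairwise distinct elements of the second. We fix such bases once for each combinatorial type. Let $a_i$ and $b_i$ be the filtration levels of $e_i$ and $\partial e_i$, with $b_i=-\infty$ if $\partial e_i=0$. Write $\pi\gamma=\sum x_ie_i$, so that $\pi\partial\gamma=\sum x_i\partial e_i$. Lemma~\ref{lem:pi} (ii) and (iii) give
\begin{equation}\label{eq:coeff}
\sum_i|x_i|e^{|\xi|a_i}\le C\|\gamma\|,\qquad\sum_i|x_i|e^{|\xi|b_i}\le C\|\partial\gamma\|.
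\end{equation}

Fix $i$, and set $b=\max(b_i+\delta,\,a_i-M\delta)$. Then $e_i$ is a relative cycle for the source of \eqref{eq:slab}. By the assumption and Lemma~\ref{lem:fill}, one has $e_i=\partial\beta+\gamma'$, with $\beta$ supported in $U_r^{b+M'\delta}$ and $\gamma'$ in $U_r^b$, both in a bounded set. Hence \eqref{eq:int} yields
\[
\Bigl|\int_{e_i}\omega\Bigr|\le CAe^{|\xi|b}\le CA\bigl(e^{D}e^{|\xi|b_i}+e^{-MD}e^{|\xi|a_i}\bigr).
\]
Together with \eqref{eq:coeff}, this proves \eqref{eq:dual}.
\end{proof}

The next result goes in the opposite direction.

\begin{proposition}\label{pro:obs}
Fix $r$. There is a constant $C$, independent of $r'$, $M$ and $M'$, with the following property. Assume that \eqref{eq:slab} is not zero, with $r'\le r/2$, $M'\ge M+1$ and $\delta\le1$. Let $\lambda\ge C/\delta$, and let $\xi\in\Z^m$ satisfy $|\xi-\lambda\sigma|\le\sqrt m$. Then $\Gamma_r$ carries a $q$-cochain $w$ and a $q$-chain $\gamma$, the latter supported in $U_{r'+C/k}$, such that $\langle w,\gamma\rangle=1$ and
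\[
\|w\|\le C,\quad\|dw\|\le Ce^{-M'\lambda\delta},\quad
\|\gamma\|\le Ck^ne^{M\lambda\delta},\quad\|\partial\gamma\|\le Ck^ne^{-\lambda\delta}.
\]
\end{proposition}

\begin{proof}
Let $\Delta$, $\pi$ and $S$ be as in \S\ref{ss:model}, for the radius $r$. By \eqref{eq:model}, the target of \eqref{eq:slab} is $H_q(\Delta^{b+M'\delta},\Delta^b)$. So there are a relative cycle $\gamma_0$ for the source, and a simplicial cocycle $\alpha$ of $(\Delta^{b+M'\delta},\Delta^b)$, whose classes pair to $1$. Refine $\Delta$ compatibly with the four sets in \eqref{eq:slab}, using (D1), and make these choices once for each combinatorial type. Then $\gamma_0$ stays in a bounded set and $\alpha$ has bounded coefficients.

Extend $\alpha$ by zero to $\Delta$, and set $w(Q)=e^{\lambda b}\alpha(\pi Q)$. Then $w$ vanishes on the cells contained in $U_r^b$, and $dw$ on those contained in $U_r^{b+M'\delta}$. Since $(\xi-\lambda\sigma)\cdot\varphi$ is bounded, the first two estimates follow.

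By the deformation theorem \cite[4.2.9]{Fed69}, one has $\gamma_0=\gamma_1+\partial\beta+\beta'$, where $\gamma_1$ is a chain of the grid and $\beta,\beta'$ are normal currents. Here $\gamma_1$ and $\partial\gamma_1$ have bounded mass. The supports of $\gamma_1,\beta$ lie within distance $Ch$ of $\supp\gamma_0$, and those of $\partial\gamma_1,\beta'$ within distance $Ch$ of $\supp\partial\gamma_0$. As $\lambda\delta$ is large, these supports are in the interiors of $U_r^{b+M'\delta}$ and of $U_r^b$, respectively. Hence $\gamma_0$, $\gamma_1$ and $\pi\gamma_1$ have the same class in the target of \eqref{eq:slab}, and $\alpha(\pi\gamma_1)=1$. For $\gamma_1$ and for $\partial\gamma_1$, the moduli of the coefficients add up to $O(k^n)$. So $\gamma=e^{-\lambda b}\gamma_1$ has the required properties.
\end{proof}

\section{Hypoellipticity}\label{se:hypo}

We now show that the slab condition governs both the local and the periodic problem.

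\subsection{Statement}

\begin{theorem}\label{thm:main}
For a real analytic tube structure and $0\le q\le n$, the following conditions are equivalent.
\begin{enumerate}[\rm(a)]
\item For every $q$-form $u$ near $0\in\R^m\times\R^n$ with $\LL u\equiv0$, there is a form $v$ such that $u\equiv\LL v$ near $0$.
\item For every $q$-form $u$ on some $\Omega_r$ with $\LL u\equiv0$, there is a form $v$ such that $u\equiv\LL v$ on some $\Omega_{r'}$.
\item Condition $\Hq$ holds.
\end{enumerate}
\end{theorem}

\begin{proof}[Plan of the proof]
The implications (c)$\Rightarrow$(b) and (c)$\Rightarrow$(a) are Propositions~\ref{pro:per} and~\ref{pro:loc}. If (c) fails, Proposition~\ref{pro:nec} contradicts both (a) and (b).
\end{proof}

\subsection{The periodic case}
We allow a parameter, in view of the next subsection.

\begin{proposition}\label{pro:per}
Assume $\Hq$. Let $u$ be a family of $q$-forms on $\Omega_{r_2}$, defined near $z=0$, with $\LL u\equiv0$. Then $u\equiv\LL v$ for a family $v$ defined near $z=0$ on some smaller $\Omega_{r''}$.
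\end{proposition}

\begin{proof}
Take $r<r_1<r_2$, and $r'$ as in $\Hq$. Expand $Iu_\xi=\sum_jz^jw_{\xi,j}$ on $\Gamma_{r_1}$. By Lemma~\ref{lem:fourier} and Cauchy's inequalities, there are $R>0$ and $N$ such that
\[
\|w_{\xi,j}\|\le Ck^NR^{-j},\qquad\|dw_{\xi,j}\|\le C_lk^{-l}R^{-j}\quad\text{for all }l.
\]
Given an integer $M\geq 1$, apply Proposition~\ref{pro:est} with $D=\log k$. For $k$ beyond a threshold $k_M$ independent of $j$, we get $w_{\xi,j}=dv_{\xi,j}+\rho_{\xi,j}$ on $\Gamma_{r'}$, with
\[
\|v_{\xi,j}\|\le k^{N+n+2}R^{-j},\qquad\|\rho_{\xi,j}\|\le k^{N+n+1-M}R^{-j}.
\]
Here one factor $k$ has absorbed the constant depending on $M$.

We may assume that $k_M$ increases to infinity. Use this decomposition for $k_M\le k<k_{M+1}$, and take $v_{\xi,j}=0$ for $k<k_1$. Summing over $j$, we find that $Iu$ is the coboundary of a tempered sequence plus a rapid sequence, for $|z|<R$. We conclude by \eqref{eq:homotopy}.
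\end{proof}

\subsection{Localization}
We need the following case of the two-constants theorem.

\begin{lemma}\label{lem:two}
Let $0<\eta<R$, and set
\[
\Sigma=\{|\Re z|\le2R,\ |\Im z|\le2R\},\qquad\Sigma_1=\Sigma\cap\{|\Im z|\ge2\eta\},\qquad\varepsilon=4e^{-R/2\eta}.
\]
Let $F$ be holomorphic near $\Sigma$ with values in a Hilbert space. If $|F|\le1$ on $\Sigma$ and $|F|\le s\le1$ on $\Sigma_1$, then $|F|\le s^{1-\varepsilon}$ for $|z|\le R$.
\end{lemma}

\begin{proof}
The harmonic function $\mu=2\Re\cosh(z/2\eta)/\cosh(R/\eta)$ is positive on the rectangle $\Sigma\cap\{|\Im z|\le2\eta\}$, and is $\ge1$ on its vertical sides. By the maximum principle, $\log|F|\le(1-\mu)\log s$ on this rectangle. Moreover $\mu\le\varepsilon$ for $|\Re z|\le R$.
\end{proof}

\begin{proposition}\label{pro:loc}
Assume $\Hq$. If $u$ is a $q$-form near the origin with $\LL u\equiv0$, then $u\equiv\LL v$ near the origin for some form $v$.
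\end{proposition}

\begin{proof}
(i) Consider the periodic functions
\[
H=\sum_{l=1}^m(1-\cos Z_l),\qquad H_0=\sum_{l=1}^m(1-\cos x_l).
\]
One has $\LL H=0$ and $H(0)=0$. Choose $R>0$ and a smooth function $\chi(x)$, equal to $1$ on $\{H_0\le4R\}$ and of support so small that $\chi u$ is a form on some $\Omega_{r_2}$. Set $e=\LL\chi\wedge u$. Then $\LL(\chi u)\equiv e$ and $\LL e\equiv0$.

On $\Omega_{3r}$ one has $|H-H_0|\le\eta$, with $\eta=Cr$. Let $p$ be as in Lemma~\ref{lem:powers}~(i). Fix $r$ so small that $3r<r_2$, $\eta<R$ and
\begin{equation}\label{eq:eps}
\varepsilon=4e^{-R/2\eta}\le\min(1/2,\,1/M'),\qquad\text{where }M'=r^{-p},
\end{equation}
and that $\Pq(r',r;1,M',\delta_0)$ holds for some $r'$ and $\delta_0$.

On $\supp e$ one has $\Re H>3R$. So we may define families on $\Omega_{3r}$ by
\[
f=\frac{e}{H-z}\quad\text{for }\Re z<3R,\qquad g=\frac{\chi u}{H-z}\quad\text{for }|\Im z|>\eta.
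\]
They satisfy $\LL f\equiv0$, and $f\equiv\LL g$ where both are defined.

\smallskip\noindent
(ii) We claim that $f\equiv\LL g'$ for a family $g'$ defined for $|z|<R$ on $\Omega_{r'/2}$. By \eqref{eq:homotopy}, it is enough to find a tempered sequence $(P_\xi)$ on $\Gamma_{r'}$, holomorphic for $|z|<R$, such that $(If_\xi-dP_\xi)$ is rapid. Finitely many $\xi$ may be ignored, and we drop the index $\xi$.

Give the cochains of $\Gamma_{2r}$ the Hilbert norm $|w|^2=\sum_Q|w(Q)|^2e^{-2\xi(Q)}$, so that $\|w\|\le|w|\le Ck^{n}\|w\|$. Set $F=If$ and $G=Ig$. By Lemma~\ref{lem:fourier}, there are a power $A$ of $k$ and a rapidly decreasing function $\tau$ of $\xi$ such that
\[
|F|\le A\ \text{ on }\Sigma,\qquad|G|\le A\ \text{ and }\ |F-dG|\le A\tau\ \text{ on }\Sigma_1.
\]
Increasing $\tau$, we may assume $e^{-\sqrt k}\le\tau<1/2$.

Take a singular value decomposition of $d$ in degree $q$. It consists of orthonormal systems $(w_i)$ and $(y_i)$, with $O(k^n)$ elements, and numbers $s_i>0$, such that $dw_i=s_iy_i$ and $d$ vanishes on the orthogonal of the $w_i$. Write
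\[
F(z)=\sum_i\alpha_i(z)y_i+F^\perp(z),
\]
with $F^\perp$ orthogonal to the $y_i$. On $\Sigma_1$ one has $|\alpha_i|\le A(s_i+\tau)$ and $|F^\perp|\le A\tau$. On $\Sigma$ both are bounded by $A$.

Let $|z|\le R$. By Lemma~\ref{lem:two}, the term $F^\perp$ and the terms with $s_i\le\tau$ are each bounded by $A(2\tau)^{1/2}$. Their sum is rapid. For the other terms, we define cochains $\rho_i$ on $\Gamma_{r'}$ with $d\rho_i=s_iy_i$ there.

If $s_i\ge1/2$, take $\rho_i=w_i$. Then $\|\alpha_is_i^{-1}\rho_i\|\le2A$.

If $\tau<s_i<1/2$, Lemma~\ref{lem:two} gives $|\alpha_i|s_i^{-1}\le2As_i^{-\varepsilon}$. Apply Proposition~\ref{pro:est} to $w_i$ with $M=1$ and $D=\log(1/s_i)/M'$. This is allowed for large $\xi$, since $D\le\sqrt k$. We get $w_i=dv_i+\rho_i$ with $\|\rho_i\|\le Ck^ns_i^{1/M'}$. By \eqref{eq:eps},
\[
\|\alpha_is_i^{-1}\rho_i\|\le Ck^nAs_i^{1/M'-\varepsilon}\le Ck^nA.
\]
Thus $P=\sum_{s_i>\tau}\alpha_is_i^{-1}\rho_i$ has the required properties, and the claim follows.

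\smallskip\noindent
(iii) The family $\chi u-(H-z)g'$ satisfies
\[
\LL\bigl(\chi u-(H-z)g'\bigr)\equiv e-(H-z)f=0.
\]
By Proposition~\ref{pro:per}, for $z$ near $0$ and $t$ near $0$ there is a family $v$ with
\begin{equation}\label{eq:subst}
\chi u-(H-z)g'\equiv\LL v.
\end{equation}
We now substitute $z=H$. If $\sum_jz^ja_j$ is a family near $z=0$, the $a_j$ grow at most geometrically in some local Sobolev norm. Hence $\sum_jH^ja_j$ converges near the origin, where $H$ is small. This operation commutes with $\LL$, since $\LL H=0$. It sends smooth families to smooth forms, and multiples of $H-z$ to zero. Applying it to \eqref{eq:subst} gives the statement, because $\chi=1$ near the origin.
\end{proof}

\subsection{Necessity}

\begin{proposition}\label{pro:nec}
Assume that $\Hq$ fails. Then there is a $q$-form $u$ on some $\Omega_r$, with $\LL u\equiv0$, such that $u\equiv\LL v$ holds on no neighborhood of the origin.
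\end{proposition}

\begin{proof}
(i) Let $r$ and $p$ be as in Lemma~\ref{lem:powers}~(ii). For each large integer $\nu$ and each integer $j\ge1$, set
\[
r'=1/\nu,\qquad M=\nu^p,\qquad M'=\nu^p+j.
\]
The map \eqref{eq:slab} is not zero for some $\sigma$, $b$ and arbitrarily small $\delta$. Let $\lambda$ be the largest solution of $\lambda\delta=\nu\log\lambda$, and let $\xi\in\Z^m$ be nearest to $\lambda\sigma$. Enumerating the pairs $(\nu,j)$, we choose the $\delta$ successively so small that $|\xi|$ at least doubles at each step and that Proposition~\ref{pro:obs} applies. For these frequencies, $k$ is comparable to $\lambda$, and we get $w_\xi$ and $\gamma_\xi$ with $\langle w_\xi,\gamma_\xi\rangle=1$ and
\begin{equation}\label{eq:modes}
\|w_\xi\|\le C,\quad\|dw_\xi\|\le C\lambda^{-\nu j},\quad
\|\gamma_\xi\|\le C\lambda^{n+\nu^{p+1}},\quad\|\partial\gamma_\xi\|\le C\lambda^{n-\nu}.
\end{equation}
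Set $w_\xi=0$ for all other $\xi$. Then $w$ is tempered and $dw$ is rapid. So $u=Ww$ is a form on $\Omega_{r/2}$ with $\LL u\equiv0$.

\smallskip\noindent
(ii) Suppose that $u=\LL v+s$ near the origin, with $s$ smooth. Shrinking the neighborhood, we may assume that it is a product and that $v$ has finite order. Let $\chi(x)$ be a cut-off function for its first factor, equal to $1$ near $0$.

We fix a large $\nu$ and let $j\to\infty$. Below, the constants implied by $O$ may depend on $\nu$, while $C$, $c$ and $N$ do not. Only points $t\in U_{2/\nu}$ are involved, and there $|\varphi|\le C/\nu$. Fix an even integer $l\ge p+2$, and set
\[
\Theta=\exp\Bigl(-\nu^{p+2}\log\lambda\,\bigl(Z_1^l+\dots+Z_m^l\bigr)\Bigr).
\]
Since $\Re(Z_1^l+\dots+Z_m^l)\ge c|x|^l-C|\varphi|^l$, one has
\begin{equation}\label{eq:Theta}
|\Theta|\le\lambda^{C-c\nu^{p+2}|x|^l}.
\end{equation}
On $\supp\chi$, each derivative of $\Theta$ costs a factor $O(\log\lambda)$. For a form $a$, consider the forms in $t$
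\[
T(a)=\int\Theta e^{-i\xi\cdot Z}\chi\,a\,dx,\qquad T'(a)=\int\Theta e^{-i\xi\cdot Z}\,\LL\chi\wedge a\,dx .
\]
Since $\Theta e^{-i\xi\cdot Z}$ is killed by $\LL$, one has $T(\LL a)=dT(a)-T'(a)$. Hence
\[
J:=\langle IT(u),\gamma_\xi\rangle=\langle IT(v),\partial\gamma_\xi\rangle-\langle IT'(v),\gamma_\xi\rangle+\langle IT(s),\gamma_\xi\rangle .
\]
By \eqref{eq:modes} and \eqref{eq:Theta}, there is $N$ such that the first two terms on the right are
\[
O(\lambda^{N-\nu})\qquad\text{and}\qquad O\bigl(\lambda^{N+\nu^{p+1}-c\nu^{p+2}}\bigr).
\]
The third is $O(\lambda^{-\infty})$, by integration by parts in $x$. So $J=O(\lambda^{-1})$ if $\nu$ is large enough.

\smallskip\noindent
(iii) We now compute $J$ from the Fourier series of $u$. Any other frequency $\xi'$ occurring in $u$ satisfies $|\xi-\xi'|\ge\frac12\max(|\xi|,|\xi'|)$. By \eqref{eq:W} and integration by parts in $x$, these frequencies contribute $O(\lambda^{-\infty})$ altogether.

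The frequency $\xi$ contributes $(\int\chi\Theta\,dx)\,Ww_\xi$ to $T(u)$. By Cauchy's theorem,
\[
\int_{\R^m}\Theta\,dx=c_0\,(\nu^{p+2}\log\lambda)^{-m/l}
\]
with $c_0>0$, independently of $t$. By \eqref{eq:Theta}, inserting $\chi$ changes this integral by $O(\lambda^{C-c\nu^{p+2}})$. As $\langle IWw_\xi,\gamma_\xi\rangle=1$, we obtain for large $\nu$
\[
J=c_0\,(\nu^{p+2}\log\lambda)^{-m/l}+O(\lambda^{-1}).
\]
This contradicts (ii).
\end{proof}

\section{Consequences and examples}\label{se:ex}

We first compare $\Hq$ with the local Morse groups of the functions $\sigma\cdot\varphi$. We then turn to solvability.

\subsection{Morse groups}
By the local conic structure of definable sets, the group
\[
E_q(\sigma)=H_q\bigl(U_r,\,U_r\cap\{\sigma\cdot\varphi<0\}\bigr)\simeq\widetilde H_{q-1}\bigl(U_r\cap\{\sigma\cdot\varphi<0\}\bigr)
\]
does not depend on small $r$. It is unchanged if the first $U_r$ is replaced by the contractible set $U_r^0$. Here $\widetilde H_{-1}(\varnothing)=\C$. For $q=0$, part (ii) below is the criterion of \cite{Mai80}.

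\begin{corollary}\label{cor:morse}\hfill
\begin{enumerate}[\rm(i)]
\item If $\LL$ is hypoelliptic in degree $q$ at the origin, then $E_q(\sigma)=0$ for all $\sigma\in S^{m-1}$.
\item The converse holds if $m=1$.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) A nonzero class in $E_q(\sigma)$ is represented, for any $r'$, by a chain in $U_{r'}^0$ with boundary in $U_{r'}^{-2\delta}$ for all small $\delta$. So \eqref{eq:slab} is not zero for $b=-\delta$, $M=1$ and any $M'$.

(ii) Let $V=\pm\varphi$. Take $r$ so small that \L ojasiewicz's inequality $|\nabla V|\ge c|V|^\theta$, with $0<\theta<1$, holds on $U_r$. If $0\notin[b,a]$, the flow of $-\nabla V/|\nabla V|^2$, stopped at the level $b$, pushes $\{V\le a\}$ into $\{V\le b\}$ and moves points by at most $C(a-b)^{1-\theta}$. Set $r'=r/4$ and $M'=M$. Choose $\delta_0$ such that this distance is less than $r/4$ when $a-b\le M\delta_0$.

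If $0\notin[b,b+M\delta]$, the flow shows that \eqref{eq:slab} is zero. Otherwise, push a given relative cycle down to a very small positive level, if it is not already in $\{V\le0\}$. By \eqref{eq:model}, its image comes from $H_q(U_{r/2}^0,U_{r/2}^b)$. This group is zero if $b=0$. If $b<0$, the vanishing of $E_q$ shows that the class comes from $H_q(U_{r/2}^a,U_{r/2}^b)$ for some $a\in[b,0)$. The flow then kills it in $U_r$.
\end{proof}

\begin{example}
The converse fails in corank two, in every degree. Consider the following suspension of Maire's system, with $s\in\R^q$:
\[
\varphi(t_1,t_2,s)=\bigl(t_1,\ t_1^3+t_1^4t_2-|s|^2\bigr).
\]
The function $\sigma\cdot\varphi$ has a critical point only if $\sigma_1=0$. Near such a point it reads $\pm(t_1^3-|s|^2)$ in suitable coordinates. So all local Morse groups vanish, at all points.

Take $\sigma=(-3\mu^2,1)$ with $\mu>0$ small, its normalization being irrelevant. Let $r\le1$, $\delta=17\mu^4$ and $b=-2\mu^3-\delta$. The set $N=U_r\cap\{s=0,\ 0\le t_1\le2\mu\}$ does not meet $U_r^b$, and $\sigma\cdot\varphi\ge0$ on its walls $t_1=0$ and $t_1=2\mu$. Hence the intersection number with $N$ is a linear form on $H_q(U_r^{-\mu^3},U_r^b)$. It takes the value $\pm1$ on the disc
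\[
\{t_1=\mu,\ t_2=0,\ |s|^2\le2\delta\},
\]
which is a relative cycle of $(U_{r'}^{b+\delta},U_{r'}^{b-\delta})$. Since $\mu^3/\delta\to\infty$ as $\mu\to0$, condition $\Hq$ fails.
\end{example}

\begin{corollary}
There is an algorithm which, given $q$ and a polynomial map $\varphi$ with real algebraic coefficients, decides whether $\LL$ is hypoelliptic in degree $q$ at the origin.
\end{corollary}

\begin{proof}
The four sets in \eqref{eq:slab} form a semialgebraic family. A partition of its parameter space, with trivializations and triangulations as in (D1), exists over the real algebraic numbers. It can be found by enumeration, since each candidate can be checked by Tarski's algorithm. Linear algebra then tells on which pieces \eqref{eq:slab} vanishes. Thus $\Hq$ becomes an explicit first order sentence, to which Tarski's algorithm applies.
\end{proof}

\subsection{Solvability}
The equivalence of (a) and (b) in Theorem~\ref{thm:main} has no counterpart for the exactness of the complex. Step (i) of the next proof checks a connectedness condition of the type introduced in \cite{Tre76}. Step (iii) tests solvability with a nonlinear first integral, as in \cite{CT91}.

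\begin{theorem}\label{thm:solv}
Let $t=(t',t'',\tau)\in\R^2\times\R^2\times\R$. Set $y_1=|t'|^2$, $y_2=|t''|^2$ and
\[
\varphi=\bigl(y_1,\ y_2,\ (y_1+y_2)^2+y_1y_2\tau^2-\tau^3\bigr).
\]
Every smooth $\LL$-closed $1$-form on some $\Omega_r$ has a smooth primitive on some $\Omega_{r'}$. However, there is a smooth $\LL$-closed $1$-form near $0\in\R^3\times\R^5$ with no smooth primitive near $0$.
\end{theorem}

\begin{proof}
Write $s=y_1+y_2$ and $A=y_1y_2$.

\smallskip\noindent
(i) We show that for every $r$ there is $r'$ such that any two points of $U_{r'}^a$ are joined by a path in $U_r^a$, for all $\sigma$ and $a$. The fibers of $t\mapsto(y,\tau)$ are connected and this map has a continuous section. So we may work in the variables $(y,\tau)$, with $y_1,y_2\ge0$. If $\sigma_3=0$, the sublevel sets are convex. Otherwise we rescale $\sigma\cdot\varphi$ to
\[
V=\ell(y)\pm(s^2+A\tau^2-\tau^3),
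\]
with $\ell$ linear. Fix a small $\tau_0>0$, and consider points with $V\le a$ and $s,|\tau|\le\rho$, where $\rho$ is much smaller than $\tau_0^2$.

Consider the sign $+$. If $\tau\ge2A/3$, then $V$ decreases as we raise $\tau$ to $\tau_0$. If $\tau<2A/3$, then $V$ decreases as we move $\tau$ to $0$. There $V$ is affine on the segment where $s$ is constant, and we move to an endpoint without increasing $V$. At that point $A=0$, and we raise $\tau$ to $\tau_0$.

Consider the sign $-$. If $\tau\notin(0,A)$, we lower $\tau$ to $-\tau_0$, and $V$ never exceeds its initial value. Let $0<\tau<A$, and set $B=A\tau^2-\tau^3$, so that $0<B\le A^3\le s^6/64$. Along the curve $\mu\mapsto(\mu y,\mu^2\tau)$, the function $V=\mu\ell-\mu^2s^2-\mu^6B$ is concave. If its derivative at $\mu=1$ is nonnegative, we follow the curve to the origin. If not, we follow it to $\mu=2$, where $V$ has dropped by at least $s^2$, and then move $\tau$ to $0$, which costs at most $64B\le s^2$. In both cases we then lower $\tau$ to $-\tau_0$.

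For either sign, we have reached within $\{V\le a\}$ a point $(y,\pm\tau_0)$ with $s\le2\rho$ and $\ell(y)\le a+C\rho^2$. On the segment joining two such points, $V\le a+C\rho^2-\tau_0^3\le a$.

\smallskip\noindent
(ii) Let $f$ be smooth and $\LL$-closed near $\T^3\times U_r$. Each $f_\xi$ is closed. Let $u_\xi$ be its primitive vanishing at a minimum point $t_\xi$ of $\xi\cdot\varphi$ on $U_{r'}$. By (i) and Lemma~\ref{lem:fill}, for $t\in U_{r'}$ the cycle $[t]-[t_\xi]$ bounds a chain of bounded mass in $U_r\cap\{\xi\cdot\varphi\le\xi\cdot\varphi(t)\}$. Hence
\[
\sup_{U_{r'}}e^{-\xi\cdot\varphi}|u_\xi|\le C\sup_{U_r}e^{-\xi\cdot\varphi}|f_\xi|.
\]
The derivatives of $u_\xi$ are controlled by the equation $du_\xi=f_\xi$. So $u=\sum e^{i\xi\cdot Z}u_\xi$ is smooth on $\Omega_{r'}$, and $\LL u=f$.

\smallskip\noindent
(iii) Suppose that every smooth $\LL$-closed $1$-form on a bounded neighborhood $N$ of $0$ has a smooth primitive near $0$. By Baire's theorem and the open mapping theorem, there are a neighborhood $N'$ and an integer $l$ such that each such form $f$ has a smooth primitive $u$ on $N'$ with $\sup_{N'}|u|\le C\|f\|_{C^l(N)}$. By the approximation theorem of \cite{BT81}, there is a neighborhood $N''$ of $0$ on which every smooth solution of $\LL g=0$ on $N'$ is a limit of polynomials in $Z$.

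For small $s_0>0$ and $\varepsilon>0$, consider the first integral
\[
\Phi=Z_3-2s_0(Z_1+Z_2)+is_0^2-i\varepsilon\cosh\frac{\pi(Z_1-Z_2)}{s_0}.
\]
One has
\[
\Im\Phi=(s-s_0)^2+\tau^2(A-\tau)-\varepsilon\cosh\frac{\pi(x_1-x_2)}{s_0}\cos\frac{\pi(y_1-y_2)}{s_0}.
\]
Let $Y$ be the box $|s-s_0|\le s_0/8$, $|y_1-y_2|\le3s_0/4$, $|\tau|\le s_0^2/32$. On $Y$ one has $A\ge13s_0^2/256>\tau$. So the sum of the first two terms is nonnegative there. On $\partial Y$ it vanishes only at points where $|y_1-y_2|=3s_0/4$, and there the cosine is negative. Hence, given $s_0$, for small $\varepsilon$ one has $\Im\Phi>0$ at all points of $\overline N$ with $(y,\tau)$ near $\partial Y$.

Let $\chi(y,\tau)$ be smooth, supported in $Y$, and equal to $1$ outside such a neighborhood of $\partial Y$ in $Y$. The closed forms $f_\lambda=\LL(\chi e^{i\lambda\Phi})$ have $C^l$ norms $O(\lambda^l)$ as $\lambda\to+\infty$. Let $u_\lambda$ be primitives as above.

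Take two points $p_0,p_1$ with $x=0$, with the same $t',t''$ such that $y_1=y_2=s_0/2$, and with $\tau=0$ and $\tau=A=s_0^2/4$, respectively. They lie in $N''$ if $s_0$ is small, and $Z(p_0)=Z(p_1)$. So $u_\lambda-\chi e^{i\lambda\Phi}$ takes the same value at both. But $\chi(p_0)=1$, $\chi(p_1)=0$ and $\Im\Phi(p_0)=-\varepsilon$. This gives $e^{\lambda\varepsilon}=O(\lambda^l)$, which is absurd.
\end{proof}

\end{document}
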